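# The Columnar Phase Boundary of Wide Hard Rectangles on the Square Lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** The onset of columnar order in a system of aligned hard rectangles of size $m\times mk$ on the square lattice is determined rigorously, to leading order in large $m$ and uniformly in the aspect ratio $k\ge2$. The critical activity satisfies $\ln(kz_c)\simeq\frac{2k}{3k-1}\,m\ln m$. Above this boundary there are $m$ columnar phases, each invariant under translations along the rows. Below it, the columnar order parameter tends to zero with increasing $m$ in every Gibbs state. For $k\gg\ln m$ the critical density obeys $1-\rho_c\simeq 3/(2m\ln m)$, whereas the Bethe approximation requires $1-\rho_c\gtrsim m^{-1/2}$. The result below the boundary also holds for strongly aligned states of the model with both orientations.

## I. INTRODUCTION

Elongated hard particles can order for purely entropic reasons, as Onsager showed for rods in three dimensions [1]. On the square lattice, Kundu and Rajesh [2] simulated rectangles of size $m\times mk$ for $m=2,3$. For $k\ge7$ they found isotropic, nematic, columnar and sublattice phases. To extend the phase diagram to larger $m$, they estimated the nematic–columnar boundary by a Bethe approximation for the model with horizontal rectangles only. In that approximation the critical density lies below a spinodal $\rho_s\simeq1-m^{-1/2}$.

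Later work has left the dependence on $m$ unsettled. Simulations give $\rho_c\approx0.727+0.226/k$ for $m=2$ and large $k$ [3], and the same value within errors when only one orientation is allowed [4]. They do not reach large $m$. Other estimates for the aligned model come from a truncated high-activity expansion [4] and from an approximate interfacial tension [5].

On the rigorous side, a nematic phase has been established for long rods [6] and long rectangles [7]. Hadas and Peled [8] proved columnar order for $2\times2$ squares using reflection positivity, which is not available for larger particles. He [7] posed the proof of columnar order for aligned rectangles at high activity as an open problem.

In this paper we solve that problem for all large $m$ and find the activity at which the order appears, including the leading constant. The model is described in Sec. II and the results are stated in Sec. III. Section IV proves columnar order above the boundary, and Sec. V proves its loss below the boundary. The critical density is computed in Sec. VI. Section VII discusses what remains open.

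## II. THE MODEL AND ITS REPRESENTATION BY TRACKS

### A. Definitions

Let $l=mk$ with $k\ge2$. A rectangle with head $(x,y)\in\mathbb Z^2$ occupies the sites of $[x,x+l)\times[y,y+m)$. Rectangles may not overlap, and each has activity $z$. The *class* of a rectangle is $y \bmod m$. In a columnar phase one class dominates.

Define $q\in(0,1)$ by $z=(1-q)q^{-l}$, and put $b=-\ln q$ and $a=kb$. Then

$$\ln z=ma+\ln\left(1-e^{-a/k}\right),\tag{1}$$

so $a$ increases with $z$. Perfectly stacked rows have pressure $b/m$, and $a$ is the work needed to open a slit of unit height along one rectangle. We also use

$$M=l(1-q),\qquad \xi=M^2e^{b},\qquad \tfrac m2\min(a,1)\le M\le\min(ma,l).\tag{2}$$

Throughout, $C$ denotes constants depending only on the parameter $\epsilon$ of the theorem. The symbol $o(1)$ refers to $m\to\infty$, uniformly in $k$ and in the stated range of $a$.

### B. A single row

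Consider the renewal process that lays down a vacancy with probability $q$ and a rod of length $l$ with probability $1-q$. An arrangement of $N$ rods on $X$ sites has probability $z^Nq^X$. The hard-rod partition function of $X$ sites is therefore $q^{-X}u(X)$, where $u(X)$ is the probability of a renewal at $X$. By the renewal theorem, $u(X)\to u_\infty=1/(q+M)$.

The gaps between rods are independent geometric variables, with mean $\bar g=lq/M$ and variance $\sigma^2=l^2/\xi$. Since $1-q^\gamma\ge\gamma(1-q)$ for $0<\gamma\le1$, a gap $g$ satisfies

$$\mathbb E\left[e^{(1-\gamma)bg};\,g>g_0\right]\le\gamma^{-1}e^{-\gamma bg_0}.\tag{3}$$

**Lemma 1.** Let $M\ge1$, $n\ge2$ and $X\ge4nl$. Then

$$\mathbb P\big(\text{a rod starts in }[X,X+\delta)\big)\le\frac{4\delta}{\sigma\sqrt n}+\frac\delta l+\frac1{n\xi},\tag{4}$$

$$|u(X)/u_\infty-1|\le6M\sqrt{\xi/n}.\tag{5}$$

*Proof.* Let $Y$ be the renewal point following the $n$th rod. Its distribution $f$ is a shifted negative binomial, hence unimodal. For $|\theta|\le\pi$ its characteristic function has modulus

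$$[1+4\sigma^2\sin^2(\theta/2)]^{-n/2}\le(1+2n\sigma^2\theta^2/\pi^2)^{-1}.$$

Integration gives $\max f\le2/(\sigma\sqrt n)$. Chebyshev's inequality gives $\mathbb P(Y>3nl)\le1/(n\xi)$.

The positions of later rods relative to $Y$ are independent of $Y$ and at least $l$ apart. By unimodality, the sum of $f$ over points at least $l$ apart is at most $2\max f+1/l$. This proves Eq. (4).

Set $u=0$ at negative arguments. Then $u(X)$ differs from $\mathbb E\,u(X-Y)$ by at most $1/(n\xi)$. Shifting $Y$ by at most $l$ changes its law by at most $l\max f$ in total variation. Hence $u$ oscillates by at most $3\sqrt{\xi/n}$ on $[X,X+l]$. The recursion $u(X)=qu(X-1)+(1-q)u(X-l)$ keeps all later values, and so $u_\infty$, within that range. This proves Eq. (5). ∎

### C. Tracks, depths and slacks

Fix $r\in\{0,\dots,m-1\}$ and call the lattice rows $y\equiv r \pmod m$ the *$r$-tracks*. Each rectangle $R$ meets exactly one of them, in a *rod*. The left end of this rod is the *position* of $R$. The *depth* $s(R)\in\{0,\dots,m-1\}$ is the height of the track above the head of $R$.

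Rods on one track are disjoint. If $R'$ lies on the next track up and shares a column with $R$, we say that $R'$ *covers* $R$. The hard core then requires $s(R')\le s(R)$. Similar ordered labels describe the defect clusters of Ref. [4]. Define the *slack*

$$d(R)=s(R)-\max\{s(R'):R'\text{ covers }R\},$$

where an empty maximum is $0$. This is a discrete form of Stanley's transfer map [9]. The rods and slacks determine the depths, working downwards. The strip of height $d(R)$ and length $l$ directly above $R$ is vacant, and the strips of different rectangles are disjoint.

Given $g_0<l$, call a vacant site *long* if its maximal horizontal run of vacancies has more than $g_0$ sites. Let $A$ count the long sites in some region, and let $A_r$ count those on $r$-tracks. Some $r$ has $A_r\ge A/m$, so for $0<\gamma<1$,

$$1\le\sum_r\exp\left[(1-\gamma)\left(bA_r-aA/l\right)\right].\tag{6}$$

Every site of a slack strip is long. For rectangles whose strips lie in the region, this gives

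$$\sum_R d(R)\le A/l.\tag{7}$$

## III. THE PHASE BOUNDARY

Let

$$a_*=\frac{2k}{3k-1}\ln m .$$

**Theorem.** For every $0<\epsilon<1$ there is an $m_0$ such that the following hold for all $m\ge m_0$ and $k\ge2$.

**(a)** If $a\ge(1+\epsilon)a_*$, there are $m$ distinct extremal Gibbs measures $\mu_0,\dots,\mu_{m-1}$, which are vertical translates of one another. Each is invariant under translation by $(1,0)$ and by $(0,m)$. In $\mu_c$, a given site is occupied by a rectangle of class other than $c$ with probability at most $\exp(-m^{\epsilon/300})$.

**(b)** If $a\le(1-\epsilon)a_*$, then in every Gibbs measure, almost surely, each class occupies a set of sites of upper density at most $\epsilon$. When both orientations are allowed, the same holds for the horizontal rectangles in any Gibbs measure whose vertical rectangles almost surely occupy upper density at most $m^{-2}$.

Let $z_c$ be the infimum of the activities at which, in some Gibbs measure of the aligned model, one class occupies at least half of the sites. Let $\rho_c$ be the fraction of occupied sites in any Gibbs measure at $z_c$.

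**Corollary.** As $m\to\infty$, uniformly in $k\ge2$,

$$\ln(kz_c)=(1+o(1))\frac{2k}{3k-1}\,m\ln m.\tag{8}$$

Moreover,

$$1-\rho_c=\begin{cases}m^{-1-2/(3k-1)+o(1)},&k\text{ fixed},\\[4pt] \dfrac{3+o(1)}{2m\ln m},&k/\ln m\to\infty.\end{cases}\tag{9}$$

The following heuristic explains $a_*$; it is not used in the proofs. Independent vertical slits would gain a free energy $e^{-a}$ per rectangle. To realize this gain, neighboring rows must stay in register to within about $le^{-a}$. Confining the rows in this way costs about $e^{2a}/\xi$ per rectangle. The two terms balance when $e^{3a}\approx\xi\approx m^2e^{a/k}$, that is, at $a\approx a_*$.

## IV. COLUMNAR ORDER ABOVE THE BOUNDARY

### A. Length scales

Assume $a\ge(1+\epsilon)a_*$. Put $\gamma=\epsilon/100$ and

$$h=\lfloor\min(\xi^{1/3},M^{9/10})\rfloor,\qquad T=\lceil10^8\xi/h^2\rceil,\qquad g_0=lM^{-19/20},$$

$$K=\lceil M^\gamma\rceil,\qquad\kappa=M^{\gamma/2}.$$

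By Eq. (2), $M\ge m/2$, $\ln M\le2a$ and $h\ge M^{2/3}/2$. Also

$$Khg_0=o(l),\qquad bg_0\ge\max(1,b)M^{1/20}.\tag{10}$$

The value of $a_*$ enters through the estimate

$$\max(h,T)\le Ce^{(1-\epsilon/3)a}.\tag{11}$$

To verify it, note that $\ln\xi\le2\ln m+2\ln a+a/k\le(3-\epsilon)a$. This bounds $h$, and it bounds $T$ when $\xi^{1/3}\le M^{9/10}$. Otherwise $e^b>M^{7/10}$, so $T\le Ce^bM^{1/5}\le Ce^{9a/14}$.

Tile the lattice by *cells* of width $Kl$ and height $Khm$. Group the cells into *blocks* that are $100$ cells high and $\lceil\xi M^{10}/K\rceil$ cells wide, with lower sides at multiples of $m$. Write $L$ for the width of a block. A block meets at most $M$ tracks and contains at most $2e^bM^{13}\le e^{30a}$ positions. Equation (5) gives

$$|u(X)/u_\infty-1|\le M^{-2}\qquad\text{for }X\ge L/M^3.\tag{12}$$

Distances between cells, or between blocks, are taken in the maximum norm. Adjacency includes diagonal neighbors unless we say "edge-connected".

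### B. The cost of changing the depth

Fix $r$. A *ladder* is a sequence of positions $x_0,\dots,x_h$ on consecutive $r$-tracks with $\sum_i|x_{i+1}-x_i|\le2l$. Its location is its lowest position.

A cell is *singular* if a ladder, or a long site on an $r$-track, lies within 15 cells of it. This depends only on the rods. A cell is *mixed* if it is not singular and the rectangles positioned in its $3\times3$ neighborhood do not all have the same depth. A rectangle with $d(R)>0$ is always positioned in a singular or mixed cell.

**Lemma 2.** At least $Kl$ long sites lie within 15 cells of any mixed cell.

*Proof.* In the region considered there are no ladders, and all gaps on the tracks are at most $g_0$.

We first prove the following claim. If $R$ has position $x_0$, then every rectangle $h$ tracks higher that meets the columns $[x_0-l,x_0+2l)$ has depth at most $s(R)$.

Let $W=[x_0-2l,x_0+3l)$, and let $J_0$ be the set of columns of $R$. Let $J_{i+1}$ be the smallest interval containing all rods on the next track that meet $J_i\cap W$. Each such rod contains an endpoint of $J_i$ or lies inside $J_i$, and it cannot fit in a gap. It therefore covers a rod of $J_i$. By induction, all rods of $J_i$ have depth at most $s(R)$.

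The left ends $e_i$ of the intervals $J_i$ satisfy

$$e_{i+1}\le\max(e_i,x_0-2l)+g_0.$$

The right ends satisfy the mirror inequality, so $J_i\cap W$ always has length at least $l-2hg_0>g_0$. If some $e_i<x_0-2l$, then $e_h\le x_0-2l+hg_0$. Otherwise every increment is at most $g_0$. Since the $e_i$ do not form a ladder, $e_h<x_0-2l+2hg_0$. In both cases $e_h\le x_0-l$. The right end is treated in the same way, which proves the claim. The claim also holds downwards, with the inequality between depths reversed.

Each further application of the claim widens the interval of columns by at least $l/2$ on both sides. Take $R,R'$ in the neighborhood of the mixed cell with $s(R')<s(R)$. Apply the claim $10K$ times upwards from $R'$, and $10K$ times downwards from $R$. We obtain an interval of $2Kl$ columns and two tracks, at most $23Kh$ tracks apart. Over this interval, depths on the upper track are at most $s(R')$ and depths on the lower track are at least $s(R)$.

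Discard the columns that lie within $g_0$ of a gap or rod end on these two tracks or on any track between them. By Eq. (10), at most $CK^2hg_0\le Kl$ columns are discarded. Each remaining column meets a rectangle on every one of these tracks, and the depth must drop between two consecutive ones. Those two rectangles enclose a vacant site whose run extends at least $\lfloor g_0\rfloor$ sites to either side. That site is long. ∎

### C. Ladders are rare

Divide the $r$-tracks into *windows* of $Tl$ columns and $h$ tracks.

**Lemma 3.** Let the tracks carry independent renewal processes. Condition on everything more than $Tl$ columns to the left of a window. The probability that a ladder is located in the window is then at most $e^{-h}$.

*Proof.* Divide the columns into bins of length $\delta=\lceil l/h\rceil\le2l/h$. Each track has a renewal within $l$ sites after the conditioned region. Equation (4), with $n=\lfloor(T-4)/4\rfloor$, shows that a rod starts in a given relevant bin with probability at most $2^{-8}$.

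The bin indices of a ladder have total variation at most $3h$. Given the first bin, there are at most $2^h\binom{4h}{h}\le2^{5h}$ such sequences.

Fix the lowest track and take the leftmost ladder located on it in the window. Either $x_0$ is within $l$ of the left edge, or some site $x_i-1$ is vacant. Otherwise the positions $x_i-l$ would form an earlier ladder. A given bin contains the start of a rod preceded by a vacancy with probability at most $\delta q(1-q)\le2qM/h$.

The total probability is therefore at most

$$h\,2^{5h}2^{-8h}\left[(h+2)+(Th+2)(h+1)\frac{2qM}{h}\right].$$

Since $Tq\le CM^2$, this is at most $M^C2^{-3h}\le e^{-h}$. ∎

### D. The Peierls estimate

Let $\Lambda$ be a large square array of blocks. Define $\mu_\Lambda$ in a box extending ten blocks beyond $\Lambda$, with the constraint that every rectangle not contained in $\Lambda$ has class $0$.

A block is *pure of class $c$* if it meets a rectangle and all rectangles meeting its $3\times3$ neighborhood have class $c$. For this definition, every block outside $\Lambda$ is regarded as meeting a rectangle of class $0$. Adjacent pure blocks have the same class. A block is *calm* if all blocks within distance 3 of it are pure. A connected set $\Gamma$ of blocks is *closed* if all its outside neighbors are calm. Only sets within five blocks of $\Lambda$ will be needed.

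**Proposition 4.** For every such connected $\Gamma$ and every $j$,

$$\mu_\Lambda(\Gamma\text{ is closed and has at least }j\text{ impure blocks})\le m^{C|\Gamma|}e^{-\kappa j/9}.$$

*Proof.* We shift the interiors of the contour, as in Dobrushin's argument for the hard-core gas [10], and then refill $\Gamma$ with perfect rows.

*Step 1: removing the contour.* In each edge-connected component of the complement of $\Gamma$, the blocks adjacent to $\Gamma$ form a connected set [11]. They therefore share one class. Fix these classes, in one of at most $m^{4|\Gamma|}$ ways. Let $O_c$ be the union of the components of class $c$, and let $t$ be the class of the infinite component. Different sets $O_c$ are more than three blocks apart.

Put $O_c'=O_c+(0,c)$. No rectangle crosses a horizontal side of $O'_c$. Fix the set $\omega_{\rm out}$ of rectangles that meet $\bigcup_cO_c'$. Let $Z_{\rm in}$ be the weight of its completions for which the event occurs with the chosen classes.

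Translate the rectangles meeting $O'_c$ by $(0,t-c)$. The free part of $\Gamma+(0,t)$ is then a union of row segments of class $t$. Fill these segments independently, with total weight $Z_{\rm fill}$.

The resulting configurations are allowed. Indeed, a pure block of nonzero class has its neighborhood inside $\Lambda$, so the boundary constraint is preserved. Each resulting configuration determines $\omega_{\rm out}$. It therefore suffices to bound $Z_{\rm in}/Z_{\rm fill}$ uniformly.

Let the filled segments have number $\nu\le M|\Gamma|$ and total length $V$. For each $r$, the part of the $r$-tracks outside $\bigcup_cO'_c$ and $\omega_{\rm out}$ also consists of $\nu$ segments of total length $V$. This holds because block heights are multiples of $m$ and every protruding rectangle has height $m$. All these segments have length at least $L-2l$. By Eq. (12),

$$Z_{\rm fill}\ge q^{-V}\left[u_\infty(1-M^{-2})\right]^\nu.\tag{13}$$

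*Step 2: summing over depths.* Let $G$ and $I$ consist of the blocks of $\Gamma$ at distance at least 2 and at least 3, respectively, from its complement. We count $A$ and $A_r$ in $G$. Within $I$, let $n_{\rm m}$ and $n_{\rm s}$ count the mixed and singular cells, and let $n_{\rm b}$ count the blocks that contain a singular cell.

The $3\times3$ neighborhood of an impure block of $\Gamma$ lies in $I$. It contains an empty block or meets rectangles of two classes, so it contains a singular or mixed cell. Hence $j\le9(n_{\rm m}+n_{\rm b})$. Inserting Eq. (6) gives

$$Z_{\rm in}\le e^{-\kappa j/9}\sum_r\sum_{\rm rods}z^Ne^{(1-\gamma)bA_r+\kappa n_{\rm b}}\sum_{\rm depths}e^{-(1-\gamma)aA/l+\kappa n_{\rm m}}.\tag{14}$$

Depths outside $I$ are fixed by the chosen classes. Depths in $I$ are determined by the slacks. Equation (7) and Lemma 2 give

$$(1-\gamma)\frac{aA}{l}\ge(1-2\gamma)a\sum_{R\text{ in }I}d(R)+\frac{\gamma aK}{10^3}\,n_{\rm m}.$$

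A cell holds at most $K^2h$ positions. Summing over its slacks therefore gives at most $e^\beta$, where $\beta=2K^2he^{-(1-2\gamma)a}$. Since $K^2\le4e^{4\gamma a}$, Eq. (11) implies

$$\beta=o(1),\qquad\beta T=o(h).\tag{15}$$

Slacks vanish outside singular and mixed cells. Summing over the possible sets of mixed cells bounds the last sum in Eq. (14) by

$$e^{\beta n_{\rm s}}\left(1+e^{\beta+\kappa-\gamma aK/10^3}\right)^{e^{30a}|\Gamma|}\le e^{\beta n_{\rm s}+|\Gamma|}.$$

*Step 3: summing over rods.* It remains to sum $z^NF$ over the rods, where

$$F=\exp[(1-\gamma)bA_r+\kappa n_{\rm b}+\beta n_{\rm s}].$$

The function $F$ does not depend on the last $L/2$ sites of any segment. Stop each renewal process at its first renewal among those sites, and apply Eq. (12) to the remainder. This gives

$$\sum_{\rm rods}z^NF\le q^{-V}\left[u_\infty(1+M^{-2})\right]^\nu\,\mathbb EF,\tag{16}$$

where $\mathbb E$ refers to independent, unconditioned renewal processes started at the left ends of the segments.

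Let $U$ be the total length of the gaps longer than $g_0$ that start in the segments. Then $A_r\le U$. A gap of length $g>g_0$ makes at most $Cg/g_0$ cells singular, and $C(\kappa+\beta)/g_0\le\gamma b/2$ by Eq. (10).

Let $n_{\rm w}$ count the windows within 15 cells of $I$ in which a ladder is located. Each contributes at most $C$ to $n_{\rm b}$ and at most $CT$ to $n_{\rm s}$. By Eq. (15) and $\kappa=o(h)$,

$$F\le\exp\left[(1-\gamma/2)bU+o(h)\,n_{\rm w}\right].$$

Separate the two terms by Hölder's inequality, with exponents $1+\gamma/4$ and $1+4/\gamma$.

For the first term, there are at most $Ce^bM^{13}|\Gamma|$ gaps. Equations (3) and (10) then give $\mathbb Ee^{(1-\gamma/4)bU}\le e^{|\Gamma|}$.

For the second term, split the windows into six families according to their horizontal index modulo 3 and their vertical index modulo 2. Within a family, Lemma 3 applies successively from left to right, and windows in one column involve disjoint tracks. There are at most $M^{13}|\Gamma|$ windows. A further use of Hölder's inequality gives

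$$\mathbb Ee^{hn_{\rm w}/12}\le(1+e^{-h/2})^{M^{13}|\Gamma|}\le e^{|\Gamma|}.$$

Thus $\mathbb EF\le e^{|\Gamma|}$. Combining Eqs. (13), (14) and (16) gives $Z_{\rm in}/Z_{\rm fill}\le me^{C|\Gamma|-\kappa j/9}$. ∎

### E. The columnar states

Call $\Gamma$ a *contour* if it is closed and at least a quarter of its blocks are not calm. Each of those blocks is within distance 3 of an impure block, which also belongs to $\Gamma$ because $\Gamma$ is closed. A contour thus has at least $|\Gamma|/196$ impure blocks.

At most $C^j$ connected sets of size $j$ contain or surround a given block. Since $\kappa\gg\ln m$, Proposition 4 gives, for $j\ge1$,

$$\mu_\Lambda(\text{a contour of size}\ge j\text{ contains or surrounds a given block})\le e^{-\kappa j/3000}.\tag{17}$$

Every connected component of non-calm blocks is a contour. A block that is not calm of class $0$ lies in such a component or is surrounded by one.

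Let $\mu_0$ be a subsequential limit of $\mu_\Lambda$, and let $\mu_c$ be its translate by $(0,c)$. These are Gibbs measures. Equation (17) shows that they are distinct and satisfy the bound in part (a).

To prove invariance and extremality we use disagreement percolation, as Hadas and Peled [8] did for squares. Van den Berg's theorem [12] states that two Gibbs measures of a Markov field coincide if independent samples almost surely have no infinite path of disagreement. Here such a path is an infinite chain of overlapping rectangles from the two samples.

Sample $\omega$ from $\mu_0$. Independently sample $\omega'$ from $\mu'$, which is $\mu_0$ or its translate by $(1,0)$ or $(0,m)$. Calm blocks of $\omega'$ are defined using the correspondingly translated grid. Call a block *uncoupled* if all rectangles of both samples that meet it have class $0$, but one of its rows has no renewal point common to the two samples.

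Condition on the rectangles not contained in the block, and on all those inside having class $0$. The rows are then independent renewal bridges. Choose $M^3/3$ test points in a row, at least $2L/M^3$ from each other and from the ends. By Eq. (12), each is a common renewal with probability at least $(4M)^{-2}$, given the past up to the preceding point. Hence any $j$ given blocks are all uncoupled with probability at most $(Me^{-M/48})^j$.

Now consider a self-avoiding path of $j$ blocks, at least a third of which are not calm. Its union with the non-calm components that meet or neighbor it is a contour. Equation (17) bounds the probability that such a path starts at a given block. This event is local, so the bound holds for $\mu_0$ as well.

These two estimates exclude an infinite path of blocks each of which is uncoupled or fails to be calm in one of the samples. Every finite set is therefore surrounded by arbitrarily large edge-connected circuits of blocks that are calm in both samples and not uncoupled. By Eq. (17), all sufficiently large such circuits have class $0$.

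A chain of overlapping rectangles crossing such a circuit would have to remain in one row and traverse a whole block. The common renewal point prevents this. Thus $\mu'=\mu_0$, which proves invariance. The same argument compares $\mu_0$ with its conditioning on any tail event of positive probability, so $\mu_0$ is extremal. This proves part (a).

## V. LOSS OF COLUMNAR ORDER BELOW THE BOUNDARY

Consider an $n\times n$ box, with $n$ a multiple of $l$, and put $\mathcal N=n^2/(ml)$. Let $Z_n$ be its partition function, $N$ the number of rectangles and $N_c$ the number of class $c$. Define

$$\psi=\lim_{n\to\infty}\frac{\ln Z_n}{\mathcal N}-ma,\qquad\phi=-\ln(1-e^{-a}).$$

Perfect rows give $\psi\ge0$. Boundary terms $O(n)$ may depend on $m$, $k$ and $z$.

### A. An upper bound

**Lemma 5.** For $m^{-2/3}\le a\le\ln m$ and every class $c$,

$$\sum_\omega z^Ne^{\phi N_c/2}\le\exp\left\{\mathcal N\left[ma+(1+o(1))\phi+\frac{C(1+\phi)}M\right]+O(n)\right\}.$$

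*Proof.* Use Eqs. (6) and (7) with $g_0=l-1$ and $\gamma=m^{-1/4}$. Each slack then has weight $e^{-(1-\gamma)ad}$. These weights sum to $e^{\phi'}$, where $\phi'=-\ln(1-e^{-(1-\gamma)a})=(1+o(1))\phi$.

Fix $r$ and the rods, and reveal the depths from the top. Call $R$ *$c$-supported* if the choice $d(R)=0$ would give it class $c$. Give such a rectangle an extra factor $e^{\phi'/2}$ when $d=0$, and an extra factor $1/2$ when $d>0$. Since

$$e^{\phi'/2}+\tfrac12(e^{\phi'}-1)\le e^{\phi'},$$

the sum over all slacks is still at most $e^{\phi'N}\le e^{\phi'\mathcal N}$.

Each residue class of lattice rows contains exactly $V=l(\mathcal N-N)$ vacant sites. The strip of a $c$-supported rectangle with $d>0$ contains $l$ vacancies in a row of residue $c-1$. The strip of a class-$c$ rectangle with $d>0$ contains $l$ vacancies in a row of residue $c$. There are therefore at most $V/l+O(n)$ rectangles of either kind. Consequently $e^{\phi N_c/2}$ is at most $e^{(1+\phi')V/l+O(n)}$ times the product of the extra factors.

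It remains to sum $z^Ne^{(1-\gamma)bA_r+\tau V}$ over the rods, where $\tau=(1+\phi')/l\le\gamma b/2$. This sum is at most $e^{ma\mathcal N}$ times a product over $\mathcal N+O(n)$ independent gaps. By Eq. (3), each gap contributes at most

$$\mathbb Ee^{\tau g}+\frac2\gamma e^{-\gamma ma/4}\le1+\frac{C(1+\phi)}M.\qquad∎$$

### B. A tilted array

**Lemma 6.** If $m^{-2/3}\le a\le(1-\epsilon)a_*$, then $\psi\ge(1-o(1))\phi$.

*Proof.* Let $n_0=\lceil m^{\epsilon/4}e^a\rceil$. Besides the gaps of Sec. II B, introduce vertical gaps, geometric with parameter $e^{-a}$, mean $\bar g'$ and variance $\sigma'^2$. Then $n_0\sigma^2\ge n_0\sigma'^2\ge m^{\epsilon/4}$.

Consider $n_0$ consecutive horizontal gaps. By Kolmogorov's inequality, their centered partial sums stay within $2\sigma\sqrt{n_0}$ with probability at least $3/4$. Their centered total has either prescribed sign with probability $1/2-o(1)$. This follows from the Berry–Esseen theorem, because $\mathbb E|g-\bar g|^3\le C\sigma^2(1+\sigma)$.

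Now take $J$ gaps, with $J$ a multiple of $n_0$. In each successive group of $n_0$, prescribe the sign opposite to the current deviation. With probability at least $5^{-J/n_0}$, all partial sums then stay within $4\sigma\sqrt{n_0}$ of their means. Call a sequence with this last property *admissible*, and define admissible vertical sequences in the same way.

Put $\delta_x=\lceil8\sigma\sqrt{n_0}\rceil$ and $\delta_y=\lceil8\sigma'\sqrt{n_0}\rceil$. Choose admissible horizontal sequences with partial sums $S^{(j)}_i$, and admissible vertical sequences with partial sums $S'^{(i)}_j$. For $1\le i,j\le J$, place a head at

$$x_{ij}=il+j\delta_x+S^{(j)}_i,\qquad y_{ij}=jm-i\delta_y+S'^{(i)}_j.$$

Admissibility gives

$$x_{i+1,j}\ge x_{ij}+l,\quad x_{i,j+1}\ge x_{ij},\quad y_{i,j+1}\ge y_{ij}+m,\quad y_{i+1,j}\le y_{ij}.$$

No two of these rectangles overlap. Indeed, take distinct $(i,j)$ and $(i',j')$ with $i'\ge i$. If $i'>i$ and $j'\ge j$, they are separated horizontally. In every other case they are separated vertically.

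By Eq. (2) and the hypothesis on $a$,

$$e^{3a}/\xi\le\begin{cases}4m^{-2\epsilon},&a\ge1,\\ Cm^{-2/3},&a<1.\end{cases}\tag{18}$$

We also have $a\sigma'\le(1+a)e^{-a/2}$. These bounds give $\delta_x<l$ and $\delta_y<m$. Any two mean positions differ by at least $l$ horizontally or $m$ vertically, and each head is within $(\delta_x/2,\delta_y/2)$ of its mean. The labels $(i,j)$ can therefore be recovered, and different sequences give different configurations.

Each admissible horizontal sequence has probability $(1-q)^Je^{-b\bar gJ+O(1)}$. Each admissible vertical sequence has probability $e^{-(\phi+a\bar g')J+O(1)}$. As $J\to\infty$, the logarithm of the total weight per rectangle is thus at least

$$ma+b\bar g+a\bar g'+\phi-4/n_0.$$

The array fills a parallelogram with area $\alpha=(l+\bar g)(m+\bar g')+\delta_x\delta_y$ per rectangle. Note that

$$\frac{a\alpha}l=ma+b\bar g+a\bar g'+w,\qquad w=\frac al(\bar g\bar g'+\delta_x\delta_y).$$

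The pressure does not depend on the shape of the region, so

$$\psi\ge\frac{ml}\alpha\left(\phi-\frac4{n_0}-w\right).$$

Since $\bar g\le\sigma$, $\bar g'\le\sigma'$ and $\phi\ge e^{-a}$, Eq. (18) gives

$$w/\phi\le C(1+a)m^{\epsilon/4}(e^{3a}/\xi)^{1/2}=o(1).$$

Finally, $1/n_0=o(\phi)$ and $\alpha=(1+o(1))ml$. ∎

In the range of Lemma 6 we have $\phi\ge m^{-4/5}$ and $(1+\phi)/M=o(\phi)$. The two lemmas therefore give $\psi=(1+o(1))\phi$. By Markov's inequality, for large $m$ and $n$,

$$\mathbb P(N_c\ge\epsilon\mathcal N)\le e^{-\epsilon\phi\mathcal N/4}.\tag{19}$$

### C. Low activity

For $a<m^{-2/3}$, free-volume estimates of the kind used by Hoover [13] suffice. Write $N=(1-\eta)\mathcal N$.

For a lower bound, place each rectangle in its own box, longer by $\lfloor l\eta/3\rfloor$ and higher by $\lfloor m\eta/3\rfloor$ than the rectangle. For $\eta\ge m^{-1/2}$ and large $n$ these boxes fit. There are thus at least $(lm\eta^2/9)^N$ configurations.

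For an upper bound, take $r=0$. Specify the rods, the set of class-$c$ rectangles and the slacks of the others. The gaps sum to $l\eta\mathcal N$, and the slacks sum to at most $m\eta\mathcal N$. Using $\binom{D+N}{N}\le(1+y)^Ne^{D/y}$, the number of configurations with given $N$ and $N_c$ is at most

$$(2e^2)^{\mathcal N}(1+l\eta)^N(1+m\eta)^{N-N_c}.$$

If $\eta\ge m^{-1/2}$ and $N_c\ge\epsilon\mathcal N$, the ratio of the upper to the lower bound is at most $(Cm^{-\epsilon/2})^{\mathcal N}$.

If $\eta<m^{-1/2}$, the weight is at most $C^{\mathcal N}(zkm)^N$. Compare this with the lower bound at $\eta=m^{-2/5}$, which gives weight at least $(zkm^{6/5}/9)^{(1-m^{-2/5})\mathcal N}$. Since $\ln(zkm)\le m^{1/3}+\ln m$, the ratio is at most $(Cm^{-1/6})^{\mathcal N}$.

Summing over $N$ and $N_c$ gives

$$\mathbb P(N_c\ge\epsilon\mathcal N)\le e^{-\mathcal N}.\tag{20}$$

### D. Arbitrary Gibbs measures

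Conditioning on any configuration outside the box weakens Eqs. (19) and (20) by a factor at most $e^{O(n)}$. The Borel–Cantelli lemma proves part (b) for the aligned model.

With both orientations allowed, the partition function can only increase. Consider configurations with at most $D=2m^{-2}\mathcal N$ vertical rectangles. Ignoring their exclusions multiplies our upper bounds by at most

$$\sum_{j\le D}\frac{(zn^2)^j}{j!}\le\left[e\max(1,zn^2/D)\right]^D\le e^{C\mathcal N(\ln m)/m}.$$

This factor is negligible in Eq. (19), because $\phi\ge m^{-4/5}$, and also in Eq. (20). Part (b) follows.

## VI. THE CRITICAL DENSITY

The function $ma+\psi$ is convex in $\ln z$, and the density of every Gibbs measure lies between its one-sided derivatives. Equation (1) gives $d\ln z/da=m(1+q/M)$. Lemma 5 gives $0\le\psi\le Ce^{-a}$ for $1\le a\le\ln m$.

Let $\frac12\ln m\le a\le\frac9{10}\ln m$, and take chords with increments $\pm m^{-1/10}$ in $a$. We obtain

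$$1-\rho=(1+o(1))\frac qM+O\left(e^{-a}m^{-9/10}\right).$$

The error term is negligible, since $q/M\ge e^{-a/2}/(ma)$. Therefore

$$1-\rho=\frac{1+o(1)}{mk\,(e^{a/k}-1)}.\tag{21}$$

The density increases with $z$, so in part (a) of the theorem the dominant class occupies a fraction $1-o(1)$ of the sites. Together with part (b), this places $z_c$ at $a=(1+o(1))a_*$. Equations (1) and (21) now give Eqs. (8) and (9).

## VII. SUMMARY AND DISCUSSION

We have located the columnar boundary of aligned $m\times mk$ rectangles for large $m$ and every $k\ge2$. The largest fraction of sites occupied by one class changes from nearly zero to nearly one within a window of relative width $o(1)$ in $\ln(kz)$. For long rectangles the vacancy fraction at the boundary is asymptotically $3/(2m\ln m)$. This is smaller than the Bethe spinodal value $m^{-1/2}$ by a factor of order $\sqrt m\ln m$. That spinodal is therefore not an upper bound on the true critical density, and the columnar phase with the period of the particle width is confined to $\rho\to1$ in the continuum limit.

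The results have several limits. Part (a) is proved only for aligned rectangles, which is the setting of the analytical estimates in Refs. [2,4,5]. With both orientations allowed, we have proved only the loss of order in strongly aligned states. Part (b) shows that the order parameter is small, not that it vanishes at finite $m$, and we have not determined the order of the transition. The width $m_0$ is not explicit. Hard squares, for which rows and columns compete on equal terms, are not covered.

Just below the boundary, the tilted array of Sec. V B reproduces the excess pressure $\psi$ to leading order. This suggests that for large $m$ the columnar phase melts into a phase with local positional order in both directions, rather than directly into an ordinary nematic. Whether that regime is a separate phase remains open.

## References

[1] L. Onsager, Ann. N.Y. Acad. Sci. **51**, 627 (1949).

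[2] J. Kundu and R. Rajesh, *Phase transitions in a system of hard rectangles on the square lattice*, arXiv:1401.5590.

[3] J. Kundu and R. Rajesh, *Asymptotic behavior of the isotropic-nematic and nematic-columnar phase boundaries for the system of hard rectangles on a square lattice*, arXiv:1409.4569.

[4] T. Nath, J. Kundu, and R. Rajesh, *High-activity expansion for the columnar phase of the hard rectangle gas*, arXiv:1411.7831.

[5] T. Nath, D. Dhar, and R. Rajesh, *Stability of columnar order in assemblies of hard rectangles or squares*, arXiv:1601.02198.

[6] M. Disertori and A. Giuliani, Commun. Math. Phys. **323**, 143 (2013).

[7] Q. He, *Rigorous bound on the aspect ratio for the formation of a nematic phase in hard rod and hard rectangle systems on $\mathbb Z^2$*, arXiv:2607.10510.

[8] D. Hadas and R. Peled, *Columnar order in random packings of $2\times2$ squares on the square lattice*, arXiv:2206.01276.

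[9] R. P. Stanley, Discrete Comput. Geom. **1**, 9 (1986).

[10] R. L. Dobrushin, Funct. Anal. Appl. **2**, 302 (1968).

[11] Á. Timár, Proc. Amer. Math. Soc. **141**, 475 (2013).

[12] J. van den Berg, Commun. Math. Phys. **152**, 161 (1993).

[13] W. G. Hoover, J. Chem. Phys. **43**, 371 (1965).
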